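\documentclass[12pt]{amsart}

\usepackage{amssymb,latexsym,amscd}
\usepackage{amsthm,amsmath}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bfr}{\mathfrak{b}}
\newcommand{\cfr}{\mathfrak{c}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\lct}{\mathrm{lct}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\divi}{\mathrm{div}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
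\newtheorem{defi}[thm]{Definition}

\begin{document}

\title[]{K-stability of smooth Fano complete intersections of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smooth Fano complete intersections other than quadrics are conjectured to be K-stable. We prove this
for every smooth complete intersection of dimension $n$, codimension $c \geq 2$ and index $r \geq 1$
such that $n+1 \geq (c+1)(r+2)$. For given index and codimension, this leaves only finitely many
families. The main step is to show that the top Koszul class of a complete intersection can be
represented with coefficients in the multiplier ideal attached to any complete flag of sections.
\end{abstract}

\maketitle

\section{Introduction}

Let $X \subset \PP^{n+c}$ be a smooth complex complete intersection of $c$ hypersurfaces of degrees
$d_1, \ldots, d_c \geq 2$. We denote by $H$ the hyperplane class, so that
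$$ -K_X = rH, \qquad r = n+1 - \sum_{i=1}^c (d_i - 1). $$
If $r \geq 1$, then $X$ is a Fano manifold of dimension $n$ and index $r$. A well-known conjecture
predicts that $X$ is then K-stable unless it is a quadric (see \cite{XZ} and the introduction of
\cite{CDD}). The difficulty is that the conjecture concerns {\em every} smooth member of each
family, so that neither symmetries nor genericity conditions are available.

\bigskip

For hypersurfaces, the case $r=1$ is due to Fujita \cite{F}, and the cases $r=2$ and $n \geq r^3$ are
due to Abban and Zhuang \cite{AZ1}, \cite{AZ2}. In this paper we are concerned with higher
codimension. Here the conjecture holds for intersections of two quadrics \cite{AGP}, and Zhuang
\cite{Z} proved it for $r = 1$ and $n \geq 10c$. Further families have recently been treated in
\cite{Hu} by the method of \cite{AZ1}. Our main result covers every index and every codimension, with
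a bound on the dimension which is linear in each of them. We state it in terms of the stability
threshold $\delta$ (see section 2.1).

\bigskip

\noindent
{\bf Theorem 1.} Let $X \subset \PP^{n+c}$ be a smooth complete intersection of codimension $c \geq 2$
and index $r \geq 1$. If
$$ n+1 \geq (c+1)(r+2), $$
then
$$ \delta(X,-K_X) \geq 1 + \frac{2}{r(r+3)}. $$
In particular $X$ is K-stable and admits a K\"ahler--Einstein metric.

\bigskip

Some instances of the hypothesis are listed in Table \eqref{ranges}. The first column improves the
bound $n \geq 10c$ of \cite{Z}. We do not prove the conjecture in full: the range left open is
discussed in section 7.1.

\begin{equation} \label{ranges}
\begin{tabular}{|c||c|c|c|c|}
\hline
case & $r=1$ & $r=2$ & $c=2$ & $c=3$ \\
\hline
K-stable for & $n \geq 3c+2$ & $n \geq 4c+3$ & $n \geq 3r+5$ & $n \geq 4r+7$ \\
\hline
\end{tabular}
\end{equation}

\bigskip

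The proof of Theorem 1 has three steps. Put $m = \sum (d_i-1)$, so that $K_X + (n+1)H = mH$. The last
Koszul homology group of the coordinate ring of $X$ is one-dimensional, and its generator has
coefficients in $H^0(X,\cO_X(m))$. First, we show that an ideal which contains the coefficients of some
representative of this generator has multiplicity at most $c$ along every subvariety of dimension at
least $c$ (Proposition \ref{multbound}). This takes the place of the multiplicity bounds of Pukhlikov
\cite{P} and Suzuki \cite{S}, but the proof is cohomological. Next, we show by induction on the
dimension that the multiplier ideal of any complete flag of sections, normalized to have degree less
than $n+1$, contains such coefficients (Proposition \ref{carry}). The induction uses the refinement of
linear series along hyperplane sections introduced in \cite{AZ1}. These two propositions are the new
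ingredients. Finally, centers of dimension less than $c$ are treated by the method of Zhuang \cite{Z},
which builds on \cite{dFEM}: one cuts by hyperplanes through a point, and compares Nadel vanishing
with a count of lattice points.

\bigskip

The first two steps do not require $X$ to be Fano. They give the following estimate, which is
independent of the degrees $d_i$. Here $A_X(E)$ is the log discrepancy of $E$ and $S_H(E)$ the
expected order of vanishing of $H$ along $E$.

\bigskip

\noindent
{\bf Theorem 2.} Let $X \subset \PP^{n+c}$ be any smooth complete intersection of dimension $n$, and
let $E$ be a prime divisor over $X$ whose center has dimension at least $c$. Then
$$ A_X(E) \geq \frac{n+1}{c+1} \, S_H(E). $$

\section{Notation and preliminaries}

\subsection{The stability threshold}

Let $X$ be a smooth projective variety, $H$ an ample divisor and $N_q = h^0(X,qH)$. For a prime
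divisor $E$ over $X$ we put
$$ S_q(E) = \frac{1}{qN_q} \max \sum_{i=1}^{N_q} \ord_E(s_i), $$
where the maximum is taken over all bases $(s_i)$ of $H^0(X,qH)$. By \cite{BJ} the limit
$S_H(E) = \lim_q S_q(E)$ exists, and the stability threshold of \cite{FO} is given by
$$ \delta(X,H) = \inf_E \frac{A_X(E)}{S_H(E)}. $$
We have $\delta(X,rH) = \delta(X,H)/r$. A Fano manifold with $\delta(X,-K_X) > 1$ is K-stable
(\cite{FO}, \cite{BJ}), hence K\"ahler--Einstein (\cite{CDS}, \cite{T}).

\bigskip

We denote by $\bfr(W) \subset \cO_X$ the base ideal of a non-zero space of sections $W$. The {\em base
ideal of a complete flag} $W_1 \subset \cdots \subset W_{N_q} = H^0(X,qH)$ is the product
$\bfr = \prod_i \bfr(W_i)$. Note that $\bfr \otimes \cO_X(qN_qH)$ is globally generated. Given $E$, we
may order a maximizing basis by decreasing values of $\ord_E$. The flag
$W_i = \langle s_1, \ldots, s_i \rangle$ then satisfies
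\begin{equation} \label{adapted}
\ord_E(\bfr) = qN_q \, S_q(E).
\end{equation}

\subsection{Multiplier ideals}

Let $X$ be smooth, $\bfr \subset \cO_X$ a non-zero ideal and $t>0$ a rational number. The multiplier
ideal $\cJ(X,\bfr^t)$ is the sheaf of functions $g$ such that
\begin{equation} \label{defJ}
\ord_E(g) > t \, \ord_E(\bfr) - A_X(E)
\end{equation}
for all prime divisors $E$ over the domain of $g$. The ideal $\cJ(X,\Delta)$ of an effective
$\QQ$-divisor is defined in the same way. We will use the following standard facts, for which we refer
to \cite{L1} Chapter 9, and to \cite{L2} section 3 for (M2).

\begin{itemize}
\item[(M1)] (Nadel vanishing) Let $X$ be projective and $L$ a divisor. If $L - K_X - \Delta$ is ample,
then $H^1(X, \cJ(X,\Delta)(L)) = 0$. If $\bfr(D)$ is globally generated and $L - K_X - tD$ is ample,
then $H^1(X,\cJ(X,\bfr^t)(L)) = 0$.

\item[(M2)] (Adjoint ideal) Let $Y \subset X$ be a smooth prime divisor not contained in the support of
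$\Delta$. There is an ideal $\cA \subset \cJ(X,\Delta)$ such that restriction of functions gives an
exact sequence
$$ 0 \lra \cJ(X,\Delta)(-Y) \lra \cA \lra \cJ(Y,\Delta_{|Y}) \lra 0. $$

\item[(M3)] (Restriction) If $Y \subset X$ is a smooth subvariety on which $\bfr$ does not vanish
identically, then $\cJ(Y,\bfr_{|Y}^t) \subset \cJ(X,\bfr^t) \cdot \cO_Y$. Equality holds if $Y$ is a
general member of a base point free linear system.

\item[(M4)] If $0<t<1$ and $D_1, \ldots, D_N$ are general members of linear systems $|W_1|, \ldots,
|W_N|$, then $\cJ(X, t\sum D_i) = \cJ(X, (\prod \bfr(W_i))^t)$. This is Bertini's theorem on a common
log resolution of the base ideals.

\item[(M5)] If $E$ has center $Z$, then $\ord_E(\cI) \leq \mult_Z(\cI) \, A_X(E)$ for every non-zero
ideal $\cI$. Here $\mult_Z$ is the order of vanishing at the generic point of $Z$.
\end{itemize}

\subsection{The Koszul complex of a complete intersection}

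From now on $X \subset \PP = \PP^{n+c}$ is a smooth complete intersection with equations
$f_1, \ldots, f_c$, where $c \geq 1$. We allow $n=0$. We denote by $V$ the space of linear forms on
$\PP$ and put
$$ R = \Sym(V)/(f_1, \ldots, f_c), \qquad m = \sum_{i=1}^c (d_i-1). $$
Thus $K_X = (m-n-1)H$, and the integers $c$ and $m$ do not change when we pass to a hyperplane section.
The ring $R$ is Cohen--Macaulay. The map $R_\ell \to H^0(X,\cO_X(\ell))$ is injective, and it is
bijective if $n \geq 1$.

\bigskip

The Koszul complex $\Lambda^\bullet V \otimes R$ has differential
$$ \partial (v_1 \wedge \cdots \wedge v_p \otimes g) = \sum_{i=1}^p (-1)^{i-1}
v_1 \wedge \cdots \wedge \widehat{v_i} \wedge \cdots \wedge v_p \otimes v_i g $$
and computes $\Tor^{\Sym(V)}_\bullet(R,\CC)$ (see \cite{G}). Since $(f_1, \ldots, f_c)$ is a regular
sequence, $\Tor_c$ is one-dimensional and lies in degree $\sum d_i = m+c$. In other words, the
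boundaries have codimension one in the space of cycles of $\Lambda^c V \otimes R_m$.

\begin{defi}
An ideal $\cI \subset \cO_X$ {\em carries the top Koszul class} if there is a cycle
$\omega \in \Lambda^c V \otimes R_m$ which is not a boundary and whose coefficients are sections of
$\cI(m)$.
\end{defi}

The ideal $\cO_X$ always has this property. For a hypersurface $\{f=0\}$, the condition says that
$f = \sum x_i g_i$ for some forms $g_i$ whose restrictions to $X$ lie in $\cI$.

\section{The top Koszul class: lifting and multiplicities}

\subsection{Lifting from a hyperplane section}

\begin{lem} \label{lift}
Let $n \geq 1$, let $Y = X \cap \{h = 0\}$ be a smooth hyperplane section, and let
$\cI \subset \cO_X$ and $\cI' \subset \cO_Y$ be ideals. Assume that
\begin{itemize}
\item[(i)] $Y$ contains no associated point of $\cO_X/\cI$,
\item[(ii)] every global section of $\cI'(m)$ is the restriction of a global section of $\cI(m)$.
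\end{itemize}
If $\cI'$ carries the top Koszul class of $Y$, then $\cI$ carries that of $X$.
\end{lem}

\begin{proof}
We write $V = V' \oplus \CC h$ and $R' = R/hR$. Let $\omega' \in \Lambda^c V' \otimes R'_m$ be a cycle
with coefficients in $\cI'$ which is not a boundary. By (ii) it lifts to an element
$\tilde{\omega} \in \Lambda^c V' \otimes H^0(X,\cI(m))$. Then $\partial \tilde{\omega} = h \eta$ for
some $\eta \in \Lambda^{c-1} V' \otimes R_m$. The coefficients of $h\eta$ lie in $\cI$, hence so do
those of $\eta$ by (i). Moreover $h \, \partial \eta = 0$, so that $\partial \eta = 0$. Therefore
$$ \omega = \tilde{\omega} - h \wedge \eta $$
is a cycle with coefficients in $\cI$. The quotient map of complexes
$\Lambda^\bullet V \otimes R \to \Lambda^\bullet V' \otimes R'$ sends $\omega$ to $\omega'$. Hence
$\omega$ is not a boundary.
\end{proof}

\subsection{A cohomological description}

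Assume $n \geq 1$. The Koszul complex of $V$ on $\PP$ is locally split exact, and the kernel of
$\Lambda^c V \otimes \cO_\PP \to \Lambda^{c-1} V \otimes \cO_\PP(1)$ is $\Omega^c_\PP(c)$. Hence, for
any ideal $\cI \subset \cO_X$, the space of cycles in $\Lambda^c V \otimes R_m$ with coefficients in
$\cI$ is $H^0(\PP, \Omega^c_\PP(m+c) \otimes \cI)$. We consider the resolution
\begin{equation} \label{resolution}
0 \lra \cE_c \lra \cdots \lra \cE_0 \lra \cO_X \lra 0, \qquad
\cE_p = \Lambda^p \Big( \bigoplus_{i=1}^c \cO_\PP(-d_i) \Big),
\end{equation}
defined by the equations of $X$. Since $\cE_c = \cO_\PP(-m-c)$, tensoring with $\Omega^c_\PP(m+c)$ and
composing the connecting homomorphisms gives a linear map
$$ \tau : H^0(\PP, \Omega^c_\PP(m+c) \otimes \cO_X) \lra H^c(\PP, \Omega^c_\PP) = \CC. $$

\begin{lem} \label{tau}
A cycle $\omega \in \Lambda^c V \otimes R_m$ is a boundary if and only if $\tau(\omega) = 0$.
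\end{lem}

\begin{proof}
For $p<c$ the bundle $\Omega^c_\PP(m+c) \otimes \cE_p$ is a sum of bundles $\Omega^c_\PP(t)$ with
$t>0$, which have no higher cohomology by Bott's formula. So all the connecting homomorphisms are
surjective, and $\tau \neq 0$.

The boundaries form the image of $H^0(\Lambda^{c+1} V \otimes \cO_X(m-1))$ under the map induced by
$\Lambda^{c+1} V \otimes \cO_\PP(m-1) \to \Omega^c_\PP(m+c)$. By naturality, the composite of this map
with $\tau$ factors through $\Lambda^{c+1} V \otimes H^c(\PP, \cO_\PP(-c-1))$. This space is zero
because $0 < c < n+c$. Thus $\tau$ vanishes on the boundaries, which have codimension one.
\end{proof}

\subsection{The multiplicity bound}

\begin{prop} \label{multbound}
Let $\cI \subset \cO_X$ carry the top Koszul class. Then $\mult_Z(\cI) \leq c$ for every irreducible
closed subvariety $Z \subsetneq X$ of dimension at least $c$.
\end{prop}

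\begin{proof}
We denote by $\cP_j \subset \cO_\PP$ and $\cQ_j \subset \cO_X$ the ideals of functions vanishing to
order at least $j$ at every point of $Z$. These are the symbolic powers of the ideals of $Z$. Suppose
that $\mult_Z(\cI) \geq c+1$. Then $\cI \subset \cQ_{c+1}$ by upper semi-continuity of the order of
vanishing.

\bigskip

Since the $f_i$ vanish on $Z$, the sheaves $\cF_p = \cP_{c+1-p} \cdot \cE_p$ form a subcomplex
\begin{equation} \label{subresolution}
0 \lra \cF_c \lra \cdots \lra \cF_0 \lra \cQ_{c+1} \lra 0
\end{equation}
of \eqref{resolution}. We claim that it is exact. This can be checked on analytic stalks at points of
$Z$. As $X$ is smooth, there are local analytic coordinates $(x,y)$ on $\PP$ in which
$y_1, \ldots, y_c$ are the local equations given by $f_1, \ldots, f_c$. A function
$\sum_\alpha g_\alpha(x) y^\alpha$ lies in $\cP_j$ if and only if $g_\alpha \in \cQ_{j-|\alpha|}$
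whenever $|\alpha| < j$. We give weight $|\alpha| + p$ to a term $g_\alpha y^\alpha$ in $\cE_p$. The
differential preserves weights. In weights greater than $c$ the complexes \eqref{resolution} and
\eqref{subresolution} coincide. In weight $w$ with $1 \leq w \leq c$, the complex
\eqref{subresolution} is the tensor product over $\CC$ of $\cQ_{c+1-w}$ with the degree $w$ part of the
Koszul complex of $\CC[y_1, \ldots, y_c]$, which is exact. In weight $0$ it is the identity of
$\cQ_{c+1}$. This proves the claim.

\bigskip

We have $\cF_c = \cP_1(-m-c)$. It follows that the restriction of $\tau$ to the cycles with
coefficients in $\cQ_{c+1}$ factors through the first map of the exact sequence
$$ H^c(\PP, \Omega^c_\PP \otimes \cP_1) \lra H^c(\PP, \Omega^c_\PP) \lra
H^c(Z, \Omega^c_\PP \otimes \cO_Z). $$
Let $\tilde{Z} \to Z$ be a resolution of singularities. Since $\dim Z \geq c$, the generator
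$c_1(\cO_\PP(1))^c$ of the middle space has non-zero pull-back to
$H^c(\tilde{Z}, \Omega^c_{\tilde{Z}})$. So the second map is injective and the first is zero. By Lemma
\ref{tau} every cycle with coefficients in $\cI$ is a boundary, a contradiction.
\end{proof}

\section{The top Koszul class: multiplier ideals of flags}

\subsection{Systems of flags and their refinements}

By a {\em system of flags} $\cW$ on $X$ we mean a finite collection of complete flags, each in some
space $R_\ell$ with $\ell \geq 0$. We list the non-zero members of all these flags as
$W_i \subset R_{\ell_i}$, $1 \leq i \leq N$, and put
$$ \bfr(\cW) = \prod_{i=1}^N \bfr(W_i), \qquad \deg \cW = \sum_{i=1}^N \ell_i. $$

Let $n \geq 1$ and let $Y = X \cap \{h=0\}$ be a smooth hyperplane section, with coordinate ring
$R' = R/hR$. As in \cite{AZ1}, we refine $\cW$ to a system $\cW'$ on $Y$. It is enough to describe this
for one flag $0 = W_0 \subset W_1 \subset \cdots \subset W_N = R_\ell$. For each $i$ we choose an
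element $h^{a_i} u_i \in W_i \setminus W_{i-1}$ with $a_i$ as large as possible.

The chosen elements with $a_i \geq a$ form a basis of $h^a R_{\ell-a}$. Indeed, if
$s \in h^a R_{\ell - a}$ lies in $W_i \setminus W_{i-1}$, then $a_i \geq a$, and we conclude by
induction on $i$ after subtracting a multiple of $h^{a_i}u_i$. Hence the restrictions $u_{i|Y}$ with
$a_i = a$ form a basis of $R'_{\ell-a}$. The subspaces
$$ W'_i = \langle u_{k|Y} \ | \ k \leq i, \ a_k = a_i \rangle \subset R'_{\ell - a_i} $$
therefore make up one complete flag in each of the spaces $R'_\ell, R'_{\ell-1}, \ldots, R'_0$. These
flags constitute $\cW'$. By construction,
\begin{equation} \label{liftW}
\text{every element of } W'_i \text{ is the restriction of some } t \in R_{\ell_i - a_i}
\text{ with } h^{a_i} t \in W_i.
\end{equation}

Repeating the construction, we obtain systems $\cW^{(j)}$ on smooth linear sections of dimension $j$,
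for $0 \leq j \leq n$, with $\cW^{(n)} = \cW$ and $\cW^{(n-1)} = \cW'$. The integers $\deg \cW^{(j)}$
are determined by Hilbert functions, so they do not depend on the hyperplanes.

\begin{lem} \label{degrees}
If $\cW$ consists of one complete flag in $R_q$, then
$$ \deg \cW^{(j)} \leq N_q \Big( \frac{j+1}{n+1} \, q + m \Big) \qquad \text{for} \ 0 \leq j \leq n. $$
\end{lem}

\begin{proof}
Let $h_0, \ldots, h_n$ be general linear forms, and refine successively along
$h_n, \ldots, h_{j+1}$. The ring $R$ is free over $\CC[h_0, \ldots, h_n]$, with a basis $\mathcal{B}$
of homogeneous elements of degree at most $m$. So $N_q$ is the number of tuples
$(u, a_0, \ldots, a_n)$ with $u \in \mathcal{B}$, $a_i \geq 0$ and $\deg u + \sum a_i = q$.

The flags of $\cW^{(j)}$ are indexed by the tuples $(a_{j+1}, \ldots, a_n)$ of sum at most $q$. Such a
flag lies in degree $q - a_{j+1} - \cdots - a_n$, and its length is the number of ways to complete the
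tuple. Hence
$$ \deg \cW^{(j)} = \sum_{(u,a_0, \ldots, a_n)} ( \deg u + a_0 + \cdots + a_j ). $$
By symmetry, the average of each $a_i$ over all tuples is at most $q/(n+1)$.
\end{proof}

\subsection{The induction on the dimension}

\begin{prop} \label{carry}
Let $n \geq 1$, let $\cW$ be a system of flags on $X$, and let $0 < \theta < 1$ be a rational number
such that
$$ \theta \deg \cW^{(j)} < j+1 \qquad \text{for} \ 0 \leq j \leq n-1. $$
Then $\cJ = \cJ(X, \bfr(\cW)^\theta)$ carries the top Koszul class.
\end{prop}

\begin{proof}
We choose a general hyperplane section $Y = X \cap \{h=0\}$. It is smooth and contains no associated
point of $\cO_X/\cJ$. Let $\cW'$ be the refinement of $\cW$ along $Y$. We will apply Lemma \ref{lift}
with $\cI = \cJ$.

\bigskip

Suppose first that $n=1$. Then $\bfr(\cW) = \cO_X(-B)$ for an effective divisor $B$, which we may
assume disjoint from $Y$, and $\cJ = \cO_X(-\lfloor \theta B \rfloor)$. Since $h^{a_i}u_i \in W_i$, the
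fixed divisor of $W_i$ is contained in $\divi(u_i)$. Hence
$$ \theta \deg B \leq \theta \deg \cW' \cdot \deg H < \deg H. $$
As $(m-1)H = K_X + H$, we get $H^1(X, \cJ(m-1)) = 0$. So $H^0(X,\cJ(m))$ maps onto
$H^0(Y,\cO_Y(m))$, and Lemma \ref{lift} applies with $\cI' = \cO_Y$.

\bigskip

Suppose now that $n \geq 2$. By induction the ideal $\cJ' = \cJ(Y, \bfr(\cW')^\theta)$ carries the top
Koszul class of $Y$. We choose general elements $t'_i \in W'_i$, lift them to elements $t_i$ as in
\eqref{liftW}, and put
$$ \Delta = \theta \sum_{i=1}^N \divi(t_i) \sim_\QQ (\theta \deg \cW') \, H. $$
The support of $\Delta$ does not contain $Y$, and $\cJ(Y,\Delta_{|Y}) = \cJ'$ by (M4). The class
$$ (m-1)H - K_X - \Delta \sim_\QQ (n - \theta \deg \cW') \, H $$
is ample, so that $H^1(X, \cJ(X,\Delta)(m-1)) = 0$ by (M1). By (M2), every global section of $\cJ'(m)$
is the restriction of a global section of $\cJ(X,\Delta)(m)$.

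It remains to check that $\cJ(X,\Delta) \subset \cJ$. On $X \setminus Y$ the form $h$ is invertible, so
$t_i$ lies in $\bfr(W_i)$, and the inclusion holds there by \eqref{defJ}. Thus the image of
$\cJ(X,\Delta)$ in $\cO_X/\cJ$ is supported in $Y$. It is zero, because $Y$ contains no associated point
of $\cO_X/\cJ$. Hence Lemma \ref{lift} applies with $\cI' = \cJ'$.
\end{proof}

\begin{cor} \label{largecenters}
Let $0 < \mu < n+1$ be rational. For all sufficiently large $q$, the base ideal $\bfr$ of any complete
flag in $H^0(X,qH)$ satisfies
$$ \frac{\mu}{qN_q} \, \ord_E(\bfr) < (c+1) \, A_X(E) $$
for every prime divisor $E$ over $X$ whose center has dimension at least $c$.
\end{cor}

\begin{proof}
Put $\theta = \mu/(qN_q)$. By Lemma \ref{degrees} we have
$$ \theta \deg \cW^{(j)} \leq \frac{\mu}{n+1} (j+1) + \frac{\mu m}{q}. $$
So the hypotheses of Proposition \ref{carry} hold for large $q$, independently of the flag. By
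Proposition \ref{multbound}, the ideal $\cJ = \cJ(X,\bfr^\theta)$ has multiplicity at most $c$ along
the center of $E$. Then \eqref{defJ} and (M5) give
\[ \theta \, \ord_E(\bfr) - A_X(E) < \ord_E(\cJ) \leq c \, A_X(E). \qedhere \]
\end{proof}

\section{Proof of Theorem 1}

\subsection{A lower bound for colengths}

The next lemma is a variant of the estimates in \cite{dFEM} and \cite{Z}. The reduction to monomial
ideals comes from \cite{dFEM}.

\begin{lem} \label{colength}
Let $x$ be a point of a smooth variety $Y$ of dimension $e$, and let $\cfr \subsetneq \cO_{Y,x}$ be an
ideal of finite colength. If $b$ is a positive integer such that $\lct_x(\cfr) < e/b$, then
$$ \dim \cO_{Y,x}/\cfr \geq \frac{1}{e} \binom{e+b}{b}. $$
\end{lem}

\begin{proof}
Using local coordinates we view $\cfr$ as an ideal of $\CC[z_1, \ldots, z_e]$. Passing to an initial
ideal preserves the colength and, by semi-continuity, does not increase the log canonical threshold. So
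we may assume that $\cfr$ is monomial.

By \cite{Ho}, $\lct(\cfr)$ is the largest $t$ such that $(1/t, \ldots, 1/t)$ lies in the Newton
polyhedron of $\cfr$. Hence the point $(b/e, \ldots, b/e)$ lies outside this polyhedron. Separating
them by a hyperplane, we find weights $w_i \geq 0$ with $\sum w_i = 1$ such that
$\sum w_i \alpha_i > b/e$ for every monomial $z^\alpha \in \cfr$.

Now let $|\alpha| \leq b$. The average of $\sum w_i \alpha_i$ over the $e$ cyclic shifts of $\alpha$ is
$|\alpha|/e \leq b/e$, so one of these shifts gives a monomial outside $\cfr$. There are
$\binom{e+b}{b}$ such exponents $\alpha$, and each orbit of the cyclic group has at most $e$ elements.
\end{proof}

\begin{lem} \label{binomial}
If $c \geq 2$ and $e \geq 2c+3$, then
$$ \frac{1}{e} \binom{e+2c+2}{2c+2} > \binom{e+2c+1}{c+1}. $$
\end{lem}

\begin{proof}
The quotient of the left side by the right side equals
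$$ \frac{(e+2c+2)(e+1)}{e \, (c+2)(c+3)} \prod_{j=2}^c \frac{e+j}{c+2+j}. $$
We have $(e+2c+2)(e+1)/e > e+2c+3 \geq 4c+6$, and each factor of the product is at least $3/2$. So the
quotient is greater than
$$ \frac{4c+6}{(c+2)(c+3)} \Big( \frac{3}{2} \Big)^{c-1}. $$
This number equals $21/20$ for $c=2$. It increases with $c$, since
$\frac{3}{2} \cdot \frac{c+2}{c+4} \geq 1$.
\end{proof}

\subsection{End of the proof}

We fix a rational number $0 < \nu < r+2$ and put
$$ \lambda = \frac{r+1}{r+3} \, \nu, \qquad \mu = (c+1)\nu. $$
The hypothesis of Theorem 1 gives $\mu < n+1$. Let $q$ be large enough for Corollary
\ref{largecenters} to apply. We claim that
\begin{equation} \label{claim}
A_X(E) > \lambda \, S_q(E) \qquad \text{for every prime divisor } E \text{ over } X.
\end{equation}

Suppose that \eqref{claim} fails for some $E$, and let $\bfr$ be the base ideal of a flag satisfying
\eqref{adapted}. For a smooth subvariety $Y \subset X$ on which $\bfr$ does not vanish identically, we
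write
$$ \cJ_Y^{[t]} = \cJ \big( Y, \bfr_{|Y}^{\, t/(qN_q)} \big). $$
By \eqref{defJ} the ideal $\cJ_X^{[\lambda]}$ vanishes at some point $x \in X$. On the other hand, by
Corollary \ref{largecenters} the zero locus $T$ of $\cJ_X^{[\nu]}$ has dimension at most $c-1$.

\bigskip

Let $Y \subset \PP^{n+1}$ be the intersection of $X$ with $c-1$ general hyperplanes through $x$. It is a
smooth complete intersection of dimension
\begin{equation} \label{dimY}
e = n-c+1 \geq (c+1)(r+1) + 1 \geq 2c+3.
\end{equation}
The ideal $\bfr$ does not vanish identically on $Y$, and $Y \cap T$ is finite. The hyperplanes through
$x$ form a base point free system on $X \setminus \{x\}$. So (M3) shows that $\cJ_Y^{[\nu]}$ has finite
colength. The class
$$ (c+1)H - K_Y - \nu H = (r+2-\nu)H $$
is ample. By (M1), $H^0(Y,\cO_Y(c+1))$ therefore maps onto the space of sections of
$\cO_Y/\cJ_Y^{[\nu]}$. Denoting by $\cfr$ the stalk of $\cJ_Y^{[\nu]}$ at $x$, we obtain
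\begin{equation} \label{upper}
\dim \cO_{Y,x}/\cfr \leq h^0(\PP^{n+1}, \cO(c+1)) = \binom{e+2c+1}{c+1}.
\end{equation}

\bigskip

By (M3) again, $\cJ_Y^{[\lambda]}$ vanishes at $x$. So there is a prime divisor $F$ over $Y$, whose
center contains $x$, such that $\lambda \, \ord_F(\bfr_{|Y}) \geq qN_q \, A_Y(F)$. Then \eqref{defJ}
gives
$$ \ord_F(\cfr) > \Big( \frac{\nu}{\lambda} - 1 \Big) A_Y(F) = \frac{2}{r+1} \, A_Y(F). $$
Together with \eqref{dimY} this shows that
$$ \lct_x(\cfr) < \frac{r+1}{2} < \frac{e}{2c+2}. $$
Lemma \ref{colength} with $b = 2c+2$ and Lemma \ref{binomial} now contradict \eqref{upper}. This proves
\eqref{claim}.

\bigskip

Letting $q \to \infty$ and then $\nu \to r+2$, we get $\delta(X,H) \geq (r+1)(r+2)/(r+3)$. Hence
$$ \delta(X,-K_X) \geq \frac{(r+1)(r+2)}{r(r+3)} = 1 + \frac{2}{r(r+3)}, $$
and the remaining assertions follow from section 2.1. \qed

\section{Proof of Theorem 2}

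Let $0 < \mu < n+1$ be rational. For large $q$ we apply Corollary \ref{largecenters} to a flag
satisfying \eqref{adapted}, and obtain $\mu \, S_q(E) < (c+1) A_X(E)$. The theorem follows on letting
$q \to \infty$ and then $\mu \to n+1$. \qed

\section{Further remarks}

\subsection{The remaining range}

For fixed $r$ and $c$, the inequality $n+1 < (c+1)(r+2)$ bounds $n$, hence also the degrees $d_i$. So
Theorem 1 omits only finitely many families of each index and codimension. It does not cover
a fixed multidegree in large dimension, where $r$ is close to $n$. The limitation comes from the factor
$c+1$ in Corollary \ref{largecenters}, for which we use only the multiplicity of the multiplier ideal.
In the slightly larger range $n+1 > (c+1)r$, Theorem 2 still shows that any divisor $E$ with
$A_X(E) \leq r S_H(E)$ has a center of dimension less than $c$.

\subsection{Sharpness of Theorem 2}

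\subsubsection{The constant} Let $L$ be a line on a smooth surface of degree $d \geq 2$ in $\PP^3$. The
class $H - tL$ is nef for $0 \leq t \leq 1$, and its self-intersection $d - 2t + (2-d)t^2$ vanishes at
$t=1$. Hence
$$ S_H(L) = \frac{1}{d} \int_0^1 \big( d - 2t + (2-d)t^2 \big) \, dt = \frac{2d-1}{3d}. $$
Thus for $(n,c) = (2,1)$ the constant $3/2$ of Theorem 2 is the best one that is independent of the
degree.

\subsubsection{The dimension of the center} For a point $p$ on a smooth plane curve of degree $d$ we
have $A_X(p) = 1$ and $S_H(p) = d/2$. The inequality of Theorem 2 fails for $d \geq 3$, so it does not
extend in general to centers of dimension $c-1$.

\end{document}
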